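\documentclass[11pt, letterpaper]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\def\r{\mathbb R}
\def\s{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\Lap}{(-\Delta)^{\gamma}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Joseph--Lundgren bifurcation diagram for the\\ fractional Gelfand problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the set of all solutions of the Gelfand problem for the fractional Laplacian in a ball, with exponential or supercritical power nonlinearity. It is a single analytic curve ending at a singular solution. According to an explicit inequality between Gamma functions, the curve either is monotone or oscillates infinitely many times, at a rate that we compute. The classical phase plane is replaced by the symbol of the conformal fractional Laplacian on the cylinder and by a Hamiltonian for the resulting non-local ODE.
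\end{abstract}

\section{Introduction and statement of results}

Let $n\geq 2$, $\gamma\in(0,1)$, and let $B$ be the unit ball of $\r^n$. Our goal is to count the solutions of the fractional Gelfand problem
\begin{equation}\label{gelfand}
\Lap u=\lambda F(u)\ \text{ in }B,\qquad u=0\ \text{ in }\r^n\setminus B,
\end{equation}
where $\lambda>0$ and, throughout the paper,
$$F(u)=e^u\qquad\text{or}\qquad F(u)=(1+u)^p,\quad p>\tfrac{n+2\gamma}{n-2\gamma}.$$
Solutions are nonnegative, and they are bounded unless we call them singular. We set $\alpha=0$ in the exponential case, $\alpha=\frac{2\gamma}{p-1}$ in the power case, and
$$\beta=\tfrac{n-2\gamma}{2},\qquad \mu=\beta-\alpha>0.$$
The answer depends on the two constants
\begin{equation}\label{AH}
A=2^{2\gamma}\frac{\Gamma(1+\gamma+\frac\alpha2)\,\Gamma(\frac{n-\alpha}{2})}{\Gamma(1+\frac\alpha2)\,\Gamma(\frac{n-\alpha}{2}-\gamma)},
\qquad
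H=2^{2\gamma}\frac{\Gamma(\frac{n+2\gamma}{4})^2}{\Gamma(\frac{n-2\gamma}{4})^2}.
\end{equation}
Here $H$ is the best constant in the fractional Hardy inequality, and $A|x|^{-2\gamma}$ is the potential obtained by linearizing the equation at its scale invariant solution in $\r^n\setminus\{0\}$.

For $\gamma=1$ the problem was solved by Gelfand \cite{Gelfand} for $n=3$, $F=e^u$, and by Joseph and Lundgren \cite{JL} in general. For $n\geq3$ the solutions form a curve that joins $(0,0)$ to a singular solution $(\lambda_\infty,u_\infty)$. If $A\leq H$, then $\lambda$ increases along the curve. If $A>H$, which for the exponential means $3\leq n\leq 9$, then $\lambda$ oscillates around $\lambda_\infty$ infinitely many times. The proof uses that every solution in the ball is, up to scaling, the restriction of one entire solution, so that the whole diagram can be read from one orbit of a planar system. For the bilaplacian see \cite{DFG}.

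For $\gamma<1$ both ingredients are lost. The radial equation has no finite dimensional phase space, and no restriction of an entire solution satisfies the exterior condition. Most of the literature on \eqref{gelfand} deals with the stable branch and its endpoint, the extremal solution. These were introduced by Ros-Oton and Serra \cite{RS3}. Boundedness of the extremal solution was studied in \cite{RS3,RO,SP}, and Xiao \cite{Xiao} has recently reached the optimal range of dimensions for convex nonlinearities. Beyond the stable branch, uniqueness for small $\lambda$ and the existence of an unbounded continuum are known for supercritical problems of power type \cite{Duke,ACGW}.

More is known in the whole space. The inequality $A>H$ governs the Liouville theorems for stable solutions \cite{DDW,HY}. For supercritical powers, the radial entire solution is unique up to scaling and asymptotic to the scale invariant one \cite{ACGW,CGHMV}, and ordered families of stable solutions were found in \cite{HIK}. To our knowledge, none of the following was known for \eqref{gelfand}: that the solution set is connected, that some $\lambda$ carries infinitely many solutions when $A>H$, or that solutions are unique when $A\leq H$. We prove all three, for every $n\geq 2$ and $\gamma\in(0,1)$.

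\begin{theorem}\label{th:curve}
For every $T\in\r$, problem \eqref{gelfand} has exactly one solution $(\lambda(T),u_T)$ such that
$$\lambda F'(u(0))=F'(0)\,e^{2\gamma T}.$$
The curve $T\mapsto(\lambda(T),u_T)\in\r\times C(\overline B)$ is real analytic, contains all the solutions, and tends to $(0,0)$ as $T\to-\infty$.
\end{theorem}

Let $\G$ be the Green operator of $\Lap$ in $B$. By a \emph{singular solution} we mean a pair $(\lambda,u)$, with $\lambda>0$ and $u$ radial and nonincreasing, such that $u=\lambda\G F(u)$ and $\lambda|x|^{2\gamma}F'(u)\to A$ as $x\to0$.

\begin{theorem}\label{th:singular}
There is exactly one singular solution $(\lambda_\infty,u_\infty)$. As $T\to+\infty$, we have $\lambda(T)\to\lambda_\infty$, and $u_T\to u_\infty$ locally uniformly in $\r^n\setminus\{0\}$.
\end{theorem}

The way in which the curve approaches its endpoint is best seen on the cylinder $\r\times\s^{n-1}$. DelaTorre and Gonz\'alez \cite{DG}, in their work on the singular fractional Yamabe problem, proposed to regard radial equations for $\Lap$ as non-local ODEs for the conformal fractional Laplacian of the cylinder. They found a Hamiltonian for such an ODE, and showed that on functions of the axial variable the operator has Fourier symbol $\Theta(i\xi)$, where
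\begin{equation}\label{symbol}
\Theta(z)=2^{2\gamma}\frac{\Gamma\big(\frac{\beta+z}{2}+\gamma\big)\,\Gamma\big(\frac{\beta-z}{2}+\gamma\big)}{\Gamma\big(\frac{\beta+z}{2}\big)\,\Gamma\big(\frac{\beta-z}{2}\big)}.
\end{equation}
Note that $\Theta(0)=H$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $\mathcal N(\lambda)$ be the number of solutions of \eqref{gelfand}.
\begin{enumerate}
\item[(i)] If $A\leq H$, then $\lambda'(T)>0$ for all $T$. Thus $\mathcal N(\lambda)=1$ for $\lambda<\lambda_\infty$, and $\mathcal N(\lambda)=0$ for $\lambda\geq\lambda_\infty$.
\item[(ii)] If $A>H$, let $\omega$ be the unique positive root of $\Theta(i\omega)=A$. There is $a_0\in\mathbb C\setminus\{0\}$ such that, for $k=0,1,2$,
\begin{equation}\label{spiral}
\frac{d^k}{dT^k}\Big(\lambda(T)-\lambda_\infty-\re\big(a_0e^{(-\mu+i\omega)T}\big)\Big)=o(e^{-\mu T})\quad\text{as }T\to+\infty.
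\end{equation}
The curve has infinitely many turning points, $\mathcal N(\lambda)=\infty$ if and only if $\lambda=\lambda_\infty$, and
\begin{equation}\label{count}
\mathcal N(\lambda)=\frac{\omega}{\pi\mu}\log\frac{1}{|\lambda-\lambda_\infty|}+O(1)\quad\text{as }\lambda\to\lambda_\infty.
\end{equation}
\end{enumerate}
\end{theorem}

For the exponential, according to the values computed in \cite{RO}, alternative (ii) occurs for $n\leq7$, for $n=8$ and $\gamma>0.282\ldots$, and for $n=9$ and $\gamma>0.632\ldots$.

\begin{remark}
By \eqref{spiral}, all but finitely many turning points are nondegenerate and lie on alternate sides of $\lambda_\infty$, at decreasing distance. For $\gamma=1$ this is true of all of them. We do not prove it for the first ones, and we do not treat $p\leq\frac{n+2\gamma}{n-2\gamma}$.
\end{remark}

Each step of the phase plane argument has a substitute coming from \eqref{symbol}. Uniqueness for the initial value problem is replaced by Proposition \ref{prop:unique}. For regular potentials in $\r^n$ this is a theorem of Frank, Lenzmann and Silvestre \cite{FLS}, based on a monotonicity formula of Cabr\'e and Sire \cite{CS}. It was applied to differences of entire solutions in \cite{CGHMV}; see also \cite{FallWeth} for eigenfunctions in a ball. We deduce it from the sign of $\Theta$ on one vertical line, in a form that allows Hardy potentials and a free exterior constant.

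The Hamiltonian of \cite{DG} becomes monotone for non-critical exponents, as was observed in \cite{Duke}. We write it as the energy of infinitely many damped oscillators. The reduction to an infinite system of ODEs, and the use of indicial roots and Wronskians in this setting, come from \cite{Duke,ODE}.

Two further arguments give the dichotomy. For (i), the log-convexity of the kernel on the cylinder yields a comparison with the scale invariant solution, although the exterior data are not ordered. For (ii), the main point is that the oscillating mode is really present, that is, $a_0\neq0$. This follows by comparing Proposition \ref{prop:unique} with the index of a Wiener--Hopf operator.\\

In Section \ref{sec:prelim} we collect known facts on the Dirichlet problem, and in Section \ref{sec:cylinder} we pass to the cylinder and study the symbol. Theorem \ref{th:curve} is proved in Section \ref{sec:curve}, and Theorem \ref{th:singular} in Section \ref{sec:ODE}. Sections \ref{sec:monotone} and \ref{sec:linear} contain the two parts of Theorem \ref{th:main}.

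\section{Preliminaries}\label{sec:prelim}

We write $r=|x|$, denote by $I=(-\Delta)^{-\gamma}$ the Riesz potential, and let $L^1_\gamma=L^1(\r^n,(1+r)^{-n-2\gamma}dx)$. Constants $C$ may depend on $n,\gamma,p$, but never on $T$. We use the following standard results.

\begin{enumerate}
\item[(F1)] \emph{The Green operator} \cite{RS1}. $\G$ preserves positivity and is bounded from $L^\infty(B)$ to $C^\gamma(\r^n)\cap H^\gamma(\r^n)$. If $|g|\leq r^{-b}$ with $b<n$, then $\G g$ is bounded in $C^\gamma$ and in $H^\gamma$ on compact subsets of $\r^n\setminus\{0\}$, and $|\G g-I(g1_B)|\leq C_b$ in $\r^n$. The second statement follows from the first: if $g$ is supported near the origin and $\phi\in C_c^\infty(B)$ equals $1$ on $B_{1/2}$, then $\G g=\phi Ig+\G\Lap((1-\phi)Ig)$.

\item[(F2)] \emph{Interior estimates} \cite{Landkof,Silvestre,RS1}. If $\psi\in L^1_\gamma$ solves $\Lap\psi=V\psi+g$ in an open set, with $V,g$ bounded, then $\psi$ is locally H\"older continuous there. If the right hand side is in $C^\sigma_{loc}$, then $\psi\in C^{\sigma+2\gamma}_{loc}$, for non-integer exponents. The corresponding bounds depend only on local norms of the data and on $\|\psi\|_{L^1_\gamma}$.

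\item[(F3)] \emph{Symmetry} \cite{FW}. Every solution of \eqref{gelfand} is radial and strictly decreasing in $B$.

\item[(F4)] \emph{The Pohozaev inequality} \cite{RS2}. If $u=\G g(u)$ is bounded and $g$ is locally Lipschitz, then $(n-2\gamma)\int_B ug(u)\leq 2n\int_B\int_0^{u}g$.
\end{enumerate}

It is convenient to move the parameter into the exterior condition. Set
$$w=u+\log\lambda,\quad f(w)=e^w,\qquad\text{or}\qquad w=\lambda^{\frac1{p-1}}(1+u),\quad f(w)=w^p.$$
Then $f'(w)=\lambda F'(u)$, and \eqref{gelfand} becomes
\begin{equation}\label{eqw}
\Lap w=f(w)\ \text{ in }B,\qquad w=c\ \text{ in }\r^n\setminus B,
\end{equation}
with $\lambda=e^c$, respectively $\lambda=c^{p-1}$ and $c>0$. The normalization in Theorem \ref{th:curve} reads $w(0)=2\gamma T$, respectively $w(0)=e^{\alpha T}$. The equation is invariant under
$$S_\tau w(x)=w(e^\tau x)+2\gamma\tau,\qquad\text{respectively}\qquad S_\tau w(x)=e^{\alpha\tau}w(e^\tau x).$$

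In the power case, (F4) applied to $w-c$ gives
$$\Big(n-2\gamma-\tfrac{2n}{p+1}\Big)\int_Bw^{p+1}\leq(n-2\gamma)\,c\int_Bw^p.$$
Since $p$ is supercritical, H\"older's inequality yields
\begin{equation}\label{poho}
\|w\|_{L^{p+1}(B)}\leq Cc.
\end{equation}

\section{The equation on $\r\times\s^{n-1}$}\label{sec:cylinder}

We use the variable $t=\log r$, so that $B$ corresponds to $t<0$. To a radial function $\psi$ we associate $y(t)=e^{\beta t}\psi(e^t)$. Then
$$r^{\beta+2\gamma}\Lap\psi=Py,$$
where $P$ is the Fourier multiplier with symbol $\Theta(i\xi)$; see \cite[Theorem 1.1]{DG}. As a singular integral \cite{DPGW},
\begin{equation}\label{P}
Py(t)=Hy(t)+\mathrm{P.V.}\int_\r\big(y(t)-y(\tau)\big)K(t-\tau)\,d\tau,
\end{equation}
where $K(t)$ is a positive multiple of $e^{-(\frac n2+\gamma)|t|}\,{}_2F_1(\frac n2+\gamma,1+\gamma;\frac n2;e^{-2|t|})$, and is comparable to $|t|^{-1-2\gamma}$ near $0$. Expanding the hypergeometric function,
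\begin{equation}\label{K}
K(t)=\sum_{j\geq0}k_je^{-b_j|t|},\qquad k_j>0,\quad b_j=\beta+2\gamma+2j.
\end{equation}
In particular $K$ is log-convex on $(0,\infty)$. Also $\sum k_jb_j^{-3}<\infty$, because $t^2K$ is integrable.

For $|\sigma|<b_0$ we set $P_\sigma=e^{-\sigma t}Pe^{\sigma t}$. Its symbol is $\Theta(\sigma+i\xi)$.

Given a solution of \eqref{eqw}, define its profile $v(t)=(S_tw)(e_1)$, so that $r^{2\gamma}f'(w)=f'(v)$. From \eqref{AH} and \eqref{symbol} we have $\Theta(\mu)=A/p$ in the power case. In the exponential case $\Theta(\mu)=0$ and $P_\mu(-2\gamma t)=-2\gamma\Theta'(\beta)=A$. Hence, for $t<0$,
\begin{equation}\label{eqv}
P_\mu v-\Theta(\mu)v=\Phi'(v),\qquad
\Phi(v)=e^v-Av\quad\text{or}\quad\Phi(v)=\frac{v^{p+1}}{p+1}-\frac{A}{2p}v^2 .
\end{equation}
In the power case we only consider $v\geq0$. The function $\Phi$ is coercive and has a strict global minimum at the point $v_*$ where $f'(v_*)=A$. Its only other critical point is $v=0$ in the power case. Subtracting the equation for $v_*$,
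\begin{equation}\label{eqdiff}
P_\mu(v-v_*)=f(v)-f(v_*).
\end{equation}

\begin{lemma}\label{lem:symbol}
In the strip $|\sigma|<b_0$ the following holds.
\begin{enumerate}
\item[(a)] $\im\Theta(\sigma+i\xi)=-\sigma\xi D(\sigma,\xi)$, with $D$ continuous and positive. The function $\Theta(\sigma)$ is strictly decreasing on $[0,b_0)$, and $\Theta(i\xi)$ has positive derivative for $\xi>0$.
\item[(b)] Locally uniformly in $\sigma$, $\Theta(\sigma+i\xi)=|\xi|^{2\gamma}(1+O(|\xi|^{-1}))$ as $|\xi|\to\infty$, and $|\Theta^{(j)}(\sigma+i\xi)|\leq C_j(1+|\xi|)^{2\gamma-j}$.
\item[(c)] $\re\big[(\gamma-i\xi)\,\Theta(\frac n2+i\xi)\big]<0$ for all $\xi\in\r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{P} and \eqref{K},
$$\Theta(z)=H+2\sum_{j}k_j\Big(\frac1{b_j}-\frac{b_j}{b_j^2-z^2}\Big),$$
which gives (a) with $D=4\sum k_jb_j|b_j^2-z^2|^{-2}$. By Stirling's formula, $\Theta(z)=(-z^2)^\gamma(1+O(|z|^{-1}))$ in sectors around the imaginary axis. This and Cauchy's estimates give (b).

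For (c) we may assume $\xi\geq0$. We must show that
$$-\frac{\Theta(\frac n2+i\xi)}{\gamma+i\xi}
=2^{2\gamma-1}\,\frac{\Gamma(\frac{\gamma-i\xi}{2})}{\Gamma(\frac{2-\gamma-i\xi}{2})}\cdot\frac{\Gamma(\frac{n+\gamma+i\xi}{2})}{\Gamma(\frac{n-\gamma+i\xi}{2})}$$
has positive real part. Its argument is
$$\Big(\int_{\gamma/2}^{1-\gamma/2}+\int_{(n-\gamma)/2}^{(n+\gamma)/2}\Big)\im\frac{\Gamma'}{\Gamma}\Big(x+\frac{i\xi}{2}\Big)\,dx .$$
The integrand equals $\sum_{j\geq0}\frac{\xi/2}{(x+j)^2+\xi^2/4}$, so it is nonnegative and nonincreasing in $x>0$. As $n\geq2$, the argument lies between $0$ and the integral over $[\frac\gamma2,1+\frac\gamma2]$. The latter equals $\arg(\gamma+i\xi)<\frac\pi2$.
\end{proof}

Part (a) locates the indicial roots:
\begin{equation}\label{noroots}
\text{if $0<\sigma<b_0$ and $\Theta(\sigma)<A$, then $\Theta(z)\neq A$ for $\sigma\leq\re z<b_0$.}
\end{equation}
Since $\Theta(\mu)<A$, we can fix once and for all $0<\delta<\min\{\gamma,\mu\}$ with $\Theta(\mu-\delta)<A$.

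\begin{lemma}\label{lem:green}
Suppose that $\Theta\neq A$ in a strip $\sigma_1\leq\re z\leq\sigma_2$ contained in $|\re z|<b_0$. There is a function $N$ such that, for every $\sigma\in[\sigma_1,\sigma_2]$, we have $e^{-\sigma t}N\in L^1(\r)$, and $y=N*g$ whenever $y$ and $g=(P-A)y$ are $O(e^{\sigma t})$ on $\r$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:symbol}(b), $(\Theta(\sigma+i\xi)-A)^{-1}$ is a symbol of negative order $-2\gamma$. Hence it has an integrable kernel and it inverts $P_\sigma-A$ on tempered distributions. By Cauchy's theorem the kernel is $e^{-\sigma t}N$ with $N$ independent of $\sigma$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $|\sigma|<b_0$, and let $\chi$ be smooth and constant on each side of $[0,1]$. Then
$$\big|[P_\sigma,\chi]y(t)\big|\leq C_{\sigma,\chi}\,e^{-\sigma t-b_0|t|}\Big(\|y\|_{C^1[-1,2]}+\int_\r|y(\tau)|e^{\sigma\tau-b_0|\tau|}d\tau\Big).$$
\end{lemma}

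\begin{proof}
By conjugation we may take $\sigma=0$. The commutator is
$$\mathrm{P.V.}\int(\chi(t)-\chi(\tau))y(\tau)K(t-\tau)\,d\tau.$$
For $t\leq-\frac12$ only $\tau\geq0$ contributes, and $K(t-\tau)\leq Ce^{-b_0|t|}e^{-b_0|\tau|}$. The case $t\geq\frac32$ is analogous. For the remaining $t$, use that $(\chi(t)-\chi(\tau))y(\tau)=\chi'(t)y(t)(t-\tau)+O(|t-\tau|^2)$ near $\tau=t$.
\end{proof}

\section{The curve of solutions}\label{sec:curve}

Let $R\in\{1,\infty\}$. We call a pair of real radial functions $(V,\psi)$ \emph{admissible in} $B_R$ if the following conditions hold:
\begin{itemize}
\item $V$ and $\psi$ are smooth in $B_R\setminus\{0\}$, $\psi\in L^1_\gamma$, and $\Lap\psi=V\psi$ in $B_R\setminus\{0\}$;
\item $V$ is nonnegative and nonincreasing, and $E(t):=e^{2\gamma t}V(e^t)$ is bounded;
\item if $R=1$, then $\psi$ is constant outside $B$, and is continuous and of class $H^\gamma$ near $\partial B$.
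\end{itemize}

\begin{proposition}\label{prop:unique}
If $(V,\psi)$ is admissible and $|\psi|\leq C\min\{r^{\gamma+\varepsilon},r^{\gamma-\varepsilon}\}$ for some $\varepsilon>0$, then $\psi\equiv0$.
\end{proposition}

\begin{proof}
The function $q(t)=e^{-\gamma t}\psi(e^t)$ is in $L^2(\r)$ and solves $P_{n/2}\,q=Eq$ for $t<\log R$. We first check that $q\in H^\gamma(\r)$. If $R=\infty$ this follows from Lemma \ref{lem:symbol}(b). If $R=1$, take $\chi=1$ for $t\leq-3$ and $\chi=0$ for $t\geq-2$. Then $P_{n/2}(\chi q)\in L^2$ by Lemma \ref{lem:cut}, so $\chi q\in H^{2\gamma}$, while $(1-\chi)q\in H^\gamma$ by assumption.

Extend $V$ by zero beyond $R$. For $h\in(0,1)$ set
$$q_h(t)=e^{\gamma h}q(t+h)=e^{-\gamma t}\psi(e^{t+h}).$$
The difference $q_h-q\in H^\gamma$ vanishes for $t\geq\log R$, so it is a valid test function. With $m(\xi)=\Theta(\frac n2+i\xi)$ and the unitary Fourier transform,
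$$\int Eq(q_h-q)\,dt=\int\re\big[m(\xi)(e^{h(\gamma-i\xi)}-1)\big]|\hat q|^2\,d\xi .$$
Since $V$ is nonincreasing,
$$\int Eq_h^2\,dt=\int V(e^{t-h})\psi(e^t)^2\,dt\geq\int Eq^2\,dt .$$
Now $2q(q_h-q)=q_h^2-q^2-(q_h-q)^2$. Thus, with $M=\frac12\sup E$, we get $\int Q_h|\hat q|^2\geq0$, where
$$hQ_h(\xi)=\re\big[m(\xi)(e^{h(\gamma-i\xi)}-1)\big]+M\big|e^{h(\gamma+i\xi)}-1\big|^2.$$
Explicitly,
\begin{align*}
hQ_h={}&(e^{h\gamma}-1)\re m+M(e^{h\gamma}-1)^2+e^{h\gamma}\sin(h\xi)\im m\\
&+e^{h\gamma}(1-\cos h\xi)(2M-\re m).
\end{align*}
By Lemma \ref{lem:symbol}(b), the last term is nonpositive for large $|\xi|$, and $|\xi\im m|\leq C(1+|\xi|)^{2\gamma}$. Hence $Q_h\leq C(1+|\xi|)^{2\gamma}$ uniformly in $h$. Letting $h\to0$, Fatou's lemma gives
$$\int\re\big[(\gamma-i\xi)m(\xi)\big]|\hat q|^2\,d\xi\geq0 .$$
By Lemma \ref{lem:symbol}(c), $q=0$.
\end{proof}

The hypothesis at the origin holds if $\psi$ is smooth there and $\psi(0)=0$, since then $\psi=O(r^2)$. For Hardy potentials much less is needed.

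\begin{corollary}\label{cor:unique}
Let $(V,\psi)$ be admissible in $B$, with $r^{2\gamma}V\to A$ as $r\to0$. If $\psi=O(r^{\sigma-\beta})$ near the origin, where $0<\sigma\leq\beta$ and $\Theta(\sigma)<A$, then $\psi\equiv0$.
\end{corollary}

\begin{proof}
Let $\sigma'=\beta+\frac32\gamma$. By \eqref{noroots}, Lemma \ref{lem:green} applies on $[\sigma,\sigma']$. Let $y=r^\beta\psi$, and take $\chi=1$ for $t\leq-L-1$, $\chi=0$ for $t\geq-L$. Then
$$\chi y=N*\big((E-A)1_{\{t<-L\}}\,\chi y+[P,\chi]y\big),$$
and the commutator is $O(e^{-b_0|t|})$. For $L$ large, this equation for $\chi y$ is solved by a Neumann series that converges both in $e^{\sigma t}L^\infty$ and in $e^{\sigma't}L^\infty$. Hence $\psi=O(r^{3\gamma/2})$, and Proposition \ref{prop:unique} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:curve}]
Let $X$ be the space of radial continuous functions on $\overline B$. Set $w^0(T)=2\gamma T$, respectively $e^{\alpha T}$. By (F3), solutions of \eqref{gelfand} correspond one-to-one to pairs $(T,w)\in\r\times X$, with $w>0$ in the power case, such that
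\begin{equation}\label{fixedpoint}
w=w^0(T)+\G f(w)-(\G f(w))(0).
\end{equation}
Call $\Sigma$ the set of these pairs. It is nonempty, by the implicit function theorem applied to $u=\lambda\G F(u)$ at $(0,0)$.

Equation \eqref{fixedpoint} is analytic, and its linearization in $w$ is a compact perturbation of the identity. If $\psi$ is in the kernel and we extend it by its boundary value, then $(f'(w),\psi)$ is admissible and $\psi(0)=0$. So $\psi=0$ by Proposition \ref{prop:unique}. Therefore $\Sigma$ is locally an analytic graph over $T$.

The projection $\Sigma\to\r$ is proper. Indeed $0\leq f(w)\leq f(w^0(T))$, so (F1) gives compactness, and in the power case the limits are positive by \eqref{poho}. Thus the projection is a covering. Two solutions with the same $T$ satisfy
$$\|w_1-w_2\|_\infty\leq Ce^{2\gamma T}\|w_1-w_2\|_\infty,$$
so they coincide when $T$ is very negative. Hence there is only one sheet.

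Finally, $\lambda\leq e^{2\gamma T}$ and $u(0)\leq Ce^{2\gamma T}(1+u(0))$, which gives the limit as $T\to-\infty$.
\end{proof}

From now on $w_T$, $c(T)$ and $v_T$ denote the solution of \eqref{eqw}, its exterior value and its profile. We also write $E_T=f'(v_T)$.

\section{ODE-type analysis}\label{sec:ODE}

We begin with bounds that are uniform along the curve.

\begin{lemma}\label{lem:apriori}
For $T\geq0$ we have $E_T\leq C$ on $t\leq0$, and $|v_T^{(k)}|\leq C_k$ on $t\leq-1$ for every $k\geq1$. In the exponential case, moreover, $|v_T(-T)|\leq C$ and
\begin{equation}\label{osc}
|v_T(t)-v_T(\tau)|\leq C(1+|t-\tau|)\quad\text{for all }t,\tau\in\r.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be smooth, radial, positive in $B$ and zero outside, and set $\varphi=x_1\phi$. By Bochner's relation, $\Lap\varphi=x_1\tilde\phi$, where $\tilde\phi$ is the fractional Laplacian of the radial function $\phi$ in dimension $n+2$. Since $\tilde\phi$ is continuous and negative where $\phi=0$, we have $\tilde\phi\leq C\phi$.

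Fix $r\leq1$ and put $d(x)=w(x-\frac r2e_1)-w(x+\frac r2e_1)$ and $\varphi_r(x)=\varphi(2x/r)$. Both are odd in $x_1$ and nonnegative for $x_1>0$. As $f$ is convex and $w$ is decreasing,
$$f'(w(r))\int d\,\varphi_r\leq\int\varphi_r\Lap d=\int d\,\Lap\varphi_r\leq Cr^{-2\gamma}\int d\,\varphi_r .$$
The integral is positive, so $E_T\leq C$.

In the exponential case we now know that $f(w)\leq C\min\{e^{2\gamma T},r^{-2\gamma}\}$. By (F1) and scaling, for all $r>0$,
\begin{align*}
w(r)-w(2r)&\leq C+C\int\big||e_1-x|^{2\gamma-n}-|2e_1-x|^{2\gamma-n}\big|\,|x|^{-2\gamma}dx,\\
w(0)-w(e^{-T})&\leq C+C\int\big||x|^{2\gamma-n}-|e_1-x|^{2\gamma-n}\big|\min\{1,|x|^{-2\gamma}\}\,dx .
\end{align*}
Both integrals are finite. This proves \eqref{osc} and the bound on $v_T(-T)$. The derivative bounds follow by iterating (F2) for $S_tw-v_T(t)$ near the unit sphere.

In the power case $w$ is positive, and $\gamma$-superharmonic in $B$. For $r\leq\frac12$, the mean value inequality \cite{Landkof} on the ball of center $\frac{3r}2e_1$ and radius $\frac r2$ gives
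$$r^{-n}\int_{B_r}w\leq Cw(3r/2).$$
Thus for $t\leq-1$ the nonincreasing function $\tilde w=S_tw/v_T(t)$ is bounded in $L^1_\gamma$, and lies between two positive constants for $\frac12\leq|x|\leq\frac32$. It solves $\Lap\tilde w=v_T(t)^{p-1}\tilde w^p$ there, so (F2) gives $|v_T^{(k)}|\leq C_kv_T$.
\end{proof}

\subsection{A monotone Hamiltonian}

Call $v$ a \emph{complete orbit} if it solves \eqref{eqv} on all of $\r$, is bounded above, and has bounded derivatives of all orders $k\geq1$. Put
$$d_j=b_j^2-\mu^2,\qquad m_j=2k_jb_j/d_j^2,$$
so that $\sum m_j<\infty$. Let $v_j$ be the convolution of $v$ with the probability density $\frac{d_j}{2b_j}e^{-b_j|t|-\mu t}$. Then
\begin{equation}\label{oscillators}
v_j''+2\mu v_j'=d_j(v_j-v),\qquad\sum_jm_jd_j(v-v_j)=\Phi'(v).
\end{equation}
To obtain the second identity, write the left hand side of \eqref{eqv} as $\mathrm{P.V.}\int(v(t)-v(t-\tau))K(\tau)e^{-\mu\tau}d\tau$, symmetrize in $\tau$ to make it absolutely convergent, and insert \eqref{K}.

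The quantities $v_j'$, $v_j''$ and $d_j(v-v_j)$ are bounded uniformly in $j$ and $t$. Hence
$$\mathcal H(t)=\Phi(v)+\frac12\sum_jm_j\big((v_j')^2-d_j(v-v_j)^2\big)$$
differs from $\Phi(v)$ by a bounded function, and can be differentiated term by term. By \eqref{oscillators},
\begin{equation}\label{dissipation}
\mathcal H'(t)=-2\mu\sum_jm_j(v_j')^2\leq0 .
\end{equation}
If $\mathcal H$ is constant, then each $v_j$ is constant, and so is $v$.

\begin{proposition}\label{prop:orbits}
Let $v$ be a complete orbit, not identically zero in the power case. Then $v(t)\to v_*$ as $t\to+\infty$. There is $\varepsilon_0>0$ such that $|v-v_*|\leq\varepsilon_0$ on $(-\infty,0]$ implies $v\equiv v_*$.
\end{proposition}

\begin{proof}
Since $\Phi$ is coercive, \eqref{dissipation} shows that $v$ is bounded on $[0,\infty)$ and that $\mathcal H$ has a finite limit at $+\infty$. Any limit of translates $v(\cdot+t_i)$ with $t_i\to+\infty$ is a complete orbit with constant Hamiltonian, hence a critical point of $\Phi$. These are isolated, so $v$ converges to one of them, and $\mathcal H(+\infty)=\Phi(v(+\infty))$.

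The same holds at $-\infty$ if $v$ is bounded on $(-\infty,0]$, which is automatic in the power case. Then $\Phi(v(+\infty))<\Phi(v(-\infty))$ unless $v$ is constant. Both claims follow, since $v_*$ is the strict minimum of $\Phi$ and there is at most one other critical point.
\end{proof}

\subsection{The entire solution and the singular solution}

The rescaled functions $W_T=S_{-T}w_T$ solve the equation in $B_{e^T}$. They have a fixed value at the origin and satisfy $f(W_T)\leq1$. By Lemma \ref{lem:apriori}, $|W_T|\leq C\log(2+r)$. Thus, by (F2), every sequence $T_i\to\infty$ has a subsequence along which $W_T$ converges to a radial nonincreasing solution $W$ of $\Lap W=f(W)$ in $\r^n$. In the power case $W>0$, by the strong maximum principle. So $W$ is smooth and the convergence holds in $C^\infty_{loc}$.

If $W_1,W_2$ are two such limits, then $\psi=W_1-W_2$ vanishes at the origin and forms an admissible pair with
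\begin{equation}\label{meanpot}
V=\int_0^1f'\big(\theta W_1+(1-\theta)W_2\big)\,d\theta .
\end{equation}
By Proposition \ref{prop:unique}, $W_1=W_2$. Hence $W_T\to W$ as $T\to\infty$. The profile $\bar v=\lim v_T(\cdot-T)$ of $W$ is a complete orbit, so $\bar v(+\infty)=v_*$.

Next we control $v_T$ between the scale of $W$ and the boundary. Set
$$\varpi_T(t)=e^{-\delta|t+T|}+e^{-\delta|t|}.$$

\begin{proposition}\label{prop:neck}
For $T$ large, $|v_T-v_*|\leq C\varpi_T$ on $[-T,0]$. In the power case, also $v_T\geq C^{-1}$ on this interval.
\end{proposition}

\begin{proof}
Let $\eta=v_T-v_*$. We claim that for each $\varepsilon\in(0,\varepsilon_0)$ there is $L$, independent of $T$, such that $|\eta|\leq\varepsilon$ on $[-T+L,-L]$.

Choose $L_0$ with $|\bar v-v_*|\leq\varepsilon/2$ on $[L_0,\infty)$. If the claim fails, there are $T_i\to\infty$ such that the first point $t_i>-T_i+L_0$ where $|\eta|=\varepsilon$ tends to $-\infty$. Also $t_i+T_i\to+\infty$, because $v_T(\cdot-T)\to\bar v$. By Lemma \ref{lem:apriori} and dominated convergence, a subsequence of $v_{T_i}(t_i+\cdot)$ converges to a complete orbit $v$. It satisfies $|v-v_*|\leq\varepsilon$ on $(-\infty,0]$, with equality at $0$. This contradicts Proposition \ref{prop:orbits}.

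The claim and Lemma \ref{lem:apriori} show that $\eta$ is bounded on $[-T,0]$. In the power case, the claim and \eqref{poho} give $c(T)\geq C^{-1}$. Together with $\bar v>0$ and $v_T\geq c(T)e^{\alpha t}$, this yields the lower bound for $v_T$.

Let $\chi_T$ be a cutoff supported in $[-T,-2]$ and equal to $1$ on $[-T+1,-3]$, built as the difference of two translates of a fixed smooth step. We apply Lemma \ref{lem:cut} to each step, noting that $b_0-\mu=2\gamma+\alpha$ and that $\eta$ grows at most linearly or like $e^{\alpha t}$ outside $[-T,0]$. By \eqref{eqdiff} and the claim, on all of $\r$,
$$|(P_\mu-A)(\chi_T\eta)|\leq C\chi_T\eta^2+C\varpi_T\leq C\varepsilon|\chi_T\eta|+C_\varepsilon\varpi_T .$$
By Lemma \ref{lem:green} on $[\mu-\delta,\mu+\delta]$, the inverse of $P_\mu-A$ has a kernel in $L^1(e^{\delta|t|}dt)$. Therefore
$$\sup\frac{|\chi_T\eta|}{\varpi_T}\leq C\varepsilon\sup\frac{|\chi_T\eta|}{\varpi_T}+C_\varepsilon,$$
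and it remains to take $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:singular}]
By Proposition \ref{prop:neck}, $\lambda(T)$ stays in a compact subset of $(0,\infty)$ as $T\to\infty$. We have $w_T=c(T)+\G f(w_T)$ and $f(w_T)\leq Cr^{-\alpha-2\gamma}$, with $\alpha+2\gamma<n$. By (F1), along subsequences $w_T$ converges locally uniformly in $\r^n\setminus\{0\}$ to a solution of $w=c+\G f(w)$. Its profile is $v_*+O(e^{\delta t})$, so it gives a singular solution.

Let $w_1,w_2$ correspond to two singular solutions. By (F1) and (F2), $\psi=w_1-w_2$ and the potential $V$ defined as in \eqref{meanpot} form an admissible pair. Moreover $r^{2\gamma}V\to A$ and $\psi=O(r^{-\alpha})$. Corollary \ref{cor:unique} with $\sigma=\mu$ gives $w_1=w_2$. This proves uniqueness, and hence the convergence of the whole family.
\end{proof}

We denote by $w_\infty$ the limit of $w_T$.

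\section{The monotone case}\label{sec:monotone}

We use the following consequence of \eqref{P}: if a nonconstant function $y$ has a global maximum at a point $t$ near which it is smooth, then
\begin{equation}\label{max}
Py(t)>Hy(t).
\end{equation}

\begin{lemma}\label{lem:nofold}
If $E_T\leq H$ on $t\leq0$, then $\lambda'(T)\neq0$. In particular this holds for $T$ very negative.
\end{lemma}

\begin{proof}
Suppose that $c'(T)=0$. Then $y=r^\beta\partial_Tw_T$ is continuous, vanishes for $t\geq0$ and at $-\infty$, and solves $Py=E_Ty$ for $t<0$. It is positive near $-\infty$, since $\partial_Tw_T(0)>0$. At its maximum we contradict \eqref{max}. The last statement follows from $E_T\leq Ce^{2\gamma T}$.
\end{proof}

\begin{proposition}\label{prop:below}
If $A\leq H$, then $E_T<A$ on $t\leq0$, for every $T$.
\end{proposition}

\begin{proof}
The quantity $\max_{t\leq0}E_T=\max_{\overline B}r^{2\gamma}f'(w_T)$ is continuous in $T$ and tends to $0$ as $T\to-\infty$. Suppose that it equals $A$ for some $T$, and set $y=e^{\mu t}(v_*-v_T)$.

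Then $y\geq0$ on $t\leq0$, $y$ is positive near $-\infty$ and tends to $0$ there, and it has a smallest zero $t_0\leq0$. On $t\geq0$ the profile $v_T$ is strictly increasing and unbounded. So there is $t_1\geq0$ with $y\geq0$ for $t\leq t_1$ and $y<0$ for $t>t_1$. By \eqref{eqdiff} and convexity,
\begin{equation}\label{sub}
Py=e^{\mu t}\big(f(v_*)-f(v_T)\big)\leq Ay\quad\text{for }t<0 .
\end{equation}

We claim that
$$J(t):=\int_{t_0}^\infty y(\tau)K(\tau-t)\,d\tau\leq0\quad\text{for all }t<t_0 .$$
If $t_0=0$, then $t_1=0$ and this is clear. If $t_0<0$, then $y$ has a double zero at $t_0$, and $Py(t_0)=0$ by the equality in \eqref{sub}. Thus
$$0=\int_\r y(\tau)K(\tau-t_0)\,d\tau\geq J(t_0),$$
with absolutely convergent integrals. Fix $t<t_0$. Since $K$ is log-convex, the quotient $Q(\tau)=K(\tau-t)/K(\tau-t_0)$ is nondecreasing for $\tau>t_0$. Hence $y(\tau)(Q(\tau)-Q(t_1))\leq0$ for such $\tau$, and $J(t)\leq Q(t_1)J(t_0)\leq0$. This proves the claim.

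Now let $\tilde y=y1_{\{t<t_0\}}$. For $t<t_0$,
$$P\tilde y=Py+J\leq A\tilde y\leq H\tilde y .$$
But $\tilde y$ has a positive global maximum at some $t<t_0$, which contradicts \eqref{max}.
\end{proof}

Thus, if $A\leq H$, then $\lambda'$ never vanishes. As $\lambda(T)$ goes from $0$ to $\lambda_\infty$, part (i) of Theorem \ref{th:main} follows.

\section{Linear analysis}\label{sec:linear}

In this section $A>H$. By Lemma \ref{lem:symbol}, the only zeros of $\Theta-A$ in $|\re z|<b_0$ are $\pm i\omega$, and they are simple. Put $\nu=-\mu+i\omega$.

Let $N_+$ and $N_-$ be the kernels of Lemma \ref{lem:green} for strips to the right and to the left of the imaginary axis. By the residue theorem, $N_+-N_-$ is a multiple of $\sin\omega t$. Hence, if $g$ is real and $|g|\leq e^{-\sigma|t-t_0|}$ with $0<\sigma<b_0$, then on all of $\r$
\begin{equation}\label{wave}
N_+*g=O(e^{\sigma(t-t_0)})\quad\text{and}\quad N_+*g=\re\big(ae^{i\omega(t-t_0)}\big)+O(e^{-\sigma(t-t_0)}),
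\end{equation}
for some $a\in\mathbb C$ with $|a|\leq C$.

\subsection{Linearization at the entire solution}

For $k=1,2$, let $Z_k=\partial_\tau^kS_\tau W|_{\tau=0}$ and $Y_k=r^\beta Z_k=e^{\mu t}\bar v^{(k)}$. The functions $Z_k$ are smooth and bounded, $Z_1(0)\neq0$, and
\begin{equation}\label{eqZ}
\Lap Z_1=f'(W)Z_1,\qquad\Lap Z_2=f'(W)Z_2+f''(W)Z_1^2 .
\end{equation}

\begin{proposition}\label{prop:inner}
There is $a_W\neq0$ such that $Y_k(t)=\re(\nu^{k-1}a_We^{i\omega t})+o(1)$ as $t\to+\infty$, for $k=1,2$.
\end{proposition}

\begin{proof}
Let $\varepsilon=\delta/3$ and $\bar E=f'(\bar v)$. Then $0<\bar E\leq C\min\{1,e^{2\gamma t}\}$, and $\bar E-A=O(e^{-\delta t})$ at $+\infty$ by Proposition \ref{prop:neck}.

On the cylinder, the Riesz potential is the convolution with an even positive function $\mathcal R$, with symbol $1/\Theta$. This function is $O(e^{-\beta|t|})$ at infinity and lies in $L^q_{loc}$ for some $q>1$. Consider
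$$M_\pm g=g-\bar E^{1/2}\,\mathcal R*(\bar E^{1/2}g)\qquad\text{on the spaces }e^{\pm\varepsilon t}L^2(\r).$$
These two operators are adjoint to each other.

\emph{Step 1: the index.} The function $\bar E^{1/2}-A^{1/2}1_{\{t>0\}}$ is bounded and vanishes at infinity, and so does $1/\Theta(\pm\varepsilon+i\xi)$. Hence, up to a compact operator, $M_\pm$ is the identity on $t<0$, and on $t>0$ it is the Wiener--Hopf operator with symbol $1-A/\Theta(\pm\varepsilon+i\xi)$.

We recall Krein's theorem \cite{Krein}: the identity minus the convolution with an integrable kernel is Fredholm on $L^2(0,\infty)$ if its symbol does not vanish, and its index is, up to a universal sign, the winding number of the symbol. In our case the two winding numbers differ by $2$, because $1-A/\Theta$ has two zeros and no poles in $|\re z|\leq\varepsilon$. The two indices are also opposite. Therefore
\begin{equation}\label{index}
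\dim\ker M_+-\dim\ker M_-=\pm1 .
\end{equation}

\emph{Step 2: the kernels.} Let $g$ be a real element of either kernel. As $2\varepsilon<\gamma$, we have $\bar E^{1/2}g\in e^{\varepsilon t}L^2$. So $y=\mathcal R*(\bar E^{1/2}g)$ and $g=\bar E^{1/2}y$ lie in this space too. In particular $\ker M_-\subset\ker M_+$.

From $y=\mathcal R*(\bar Ey)$ and finitely many applications of Young's inequality, $y=O(e^{\varepsilon t})$. Thus $\psi=r^{-\beta}y$ is $O(r^{\varepsilon-\beta})$ and solves $\psi=I(f'(W)\psi)$. By (F2) it is smooth and bounded. Proposition \ref{prop:unique}, applied to $Z_1(0)\psi-\psi(0)Z_1$, shows that $y$ is a multiple of $Y_1$. Hence $\dim\ker M_+\leq1$. Comparing with \eqref{index}, we conclude that $\ker M_-=\{0\}$, that $\ker M_+$ is spanned by $\bar E^{1/2}Y_1$, and that $Y_1=O(e^{\varepsilon t})$.

\emph{Step 3: the expansion.} Since also $Y_1=O(e^{\beta t})$, we have
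$$(P-A)Y_1=(\bar E-A)Y_1=O(e^{-2\varepsilon|t|}).$$
By Lemma \ref{lem:green} and \eqref{wave}, $Y_1=\re(a_We^{i\omega t})+O(e^{-2\varepsilon t})$. If $a_W$ were zero, $\bar E^{1/2}Y_1$ would be a nonzero element of $\ker M_-$. So $a_W\neq0$.

Finally, $Y_1''$ is bounded on $t\geq0$ by (F2). By interpolation the expansion can be differentiated once, with error $o(1)$, and $Y_2=Y_1'-\mu Y_1$.
\end{proof}

\begin{remark}
Integrating, $\bar v-v_*=\re(\nu^{-1}a_We^{\nu t})+o(e^{-\mu t})$. So $W$ crosses the scale invariant solution infinitely many times.
\end{remark}

\subsection{Linearization at the singular solution}

Let $\mathcal Y$ be the real vector space of functions $y=r^\beta\psi$, continuous on $\r$, such that for some $\kappa=\kappa(y)\in\r$ and $a=a(y)\in\mathbb C$,
$$\psi=\kappa+\G\big(f'(w_\infty)\psi\big),\qquad y=\re(ae^{i\omega t})+O(e^{\delta t})\quad\text{as }t\to-\infty .$$
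Note that $\kappa(y)=y(0)$.

\begin{lemma}\label{lem:outer}
The map $a:\mathcal Y\to\mathbb C$ is injective. If it is onto, there is $\kappa_0\in\mathbb C\setminus\{0\}$ such that $\kappa(y)=\re(\kappa_0\,a(y))$ for all $y\in\mathcal Y$.
\end{lemma}

\begin{proof}
Injectivity is Corollary \ref{cor:unique} with $\sigma=\delta$. For the second statement we must exclude $\kappa\equiv0$. In that case, combining two elements of $\mathcal Y$, we find a complex function $y=e^{i\omega t}+O(e^{\delta t})$ that vanishes for $t\geq0$ and solves $Py=Ey$ for $t<0$, with $E$ real and bounded.

Write $y=\chi e^{i\omega t}+y^\flat$, where $\chi=1$ for $t\leq-3$ and $\chi=0$ for $t\geq-2$. By (F2) and interpolation, $y^\flat$ and its derivative decay exponentially at $-\infty$. With (F1), it follows that $e^{\sigma t}y^\flat$ is bounded in $H^\gamma(\r)$ as $\sigma\to0^+$.

The function $y_\sigma=\sqrt\sigma\,e^{\sigma t}y\in H^\gamma$ solves $P_{-\sigma}y_\sigma=Ey_\sigma$ on $t<0$. We test with its conjugate and take imaginary parts. By Lemma \ref{lem:symbol}(a),
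\begin{equation}\label{wronskian}
\int\xi D(-\sigma,\xi)\,|\hat y_\sigma(\xi)|^2\,d\xi=0 .
\end{equation}
By Lemma \ref{lem:symbol}(b) and the mean value theorem, $|\xi D(-\sigma,\xi)|\leq C(1+|\xi|)^{2\gamma}$. So $y^\flat$ does not contribute in the limit $\sigma\to0$. The Fourier transform of the main term has squared modulus
$$\frac{\sigma}{\sigma^2+(\xi-\omega)^2}\,\big|\widehat{\chi'e^{\sigma t}}(\xi-\omega)\big|^2 .$$
The last factor decays rapidly, uniformly in $\sigma$, and the product tends to one half of the Dirac mass at $\omega$. Thus \eqref{wronskian} gives $\omega D(0,\omega)=0$, a contradiction.
\end{proof}

\subsection{Matching}

\begin{proposition}\label{prop:match}
The map $a$ is onto, and for $k=1,2$,
$$c^{(k)}(T)=\re\big(\kappa_0a_W\nu^{k-1}e^{\nu T}\big)+o(e^{-\mu T})\quad\text{as }T\to+\infty .$$
\end{proposition}

\begin{proof}
Let $\psi_k=\partial_T^kw_T$. Then
\begin{equation}\label{eqpsi}
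\psi_k=c^{(k)}(T)+\G\big(f'(w_T)\psi_k+g_k\big),\qquad g_1=0,\quad g_2=f''(w_T)\psi_1^2 .
\end{equation}
We use two rescalings,
$$y_k=e^{\mu T}r^\beta\psi_k,\qquad\Psi_k(x)=e^{-\alpha T}\psi_k(e^{-T}x).$$
They are related by $e^{\beta t}\Psi_k(e^t)=y_k(t-T)$. We have $y_k(0)=e^{\mu T}c^{(k)}(T)$ and $\Psi_k(0)=Z_k(0)$. In $B_{e^T}$, the functions $\Psi_k$ solve \eqref{eqZ} with $W_T$ in place of $W$. On $t<0$,
$$Py_k=E_Ty_k+\rho_k,\qquad\rho_1=0,\quad\rho_2=e^{-\mu(t+T)}f''(v_T)\,y_1^2 .$$

We treat first $k=1$ and then $k=2$, by the same argument. For $k=1$ it will show that $y_1$ is uniformly bounded on $t\leq0$ and that $\Psi_1\to Z_1$ in $C^\infty_{loc}$. So, when $k=2$, we know that $\rho_2$ is bounded on $t\leq0$ and is $O(e^{-\mu(t+T)})$ on $[-T,0]$.

Let $\Lambda=\max\{1,\sup_{t\leq0}|y_k|\}$ and $\tilde y=y_k/\Lambda$. Take any sequence $T\to\infty$. Passing to a subsequence, assume that $1/\Lambda\to\ell\in[0,1]$ and $e^{i\omega T}\to\zeta$.

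\emph{The middle region.} We have $|\tilde y|\leq\max\{1,e^{\beta t}\}$. With $\chi_T$ as before, Proposition \ref{prop:neck}, (F2) and Lemma \ref{lem:cut} give $|(P-A)(\chi_T\tilde y)|\leq C\varpi_T$ on $\r$. Split this function into two parts, bounded by multiples of the two terms of $\varpi_T$. We apply the second formula in \eqref{wave} to the part centered at $-T$, and the first formula to the other one. This yields
\begin{equation}\label{middle}
\tilde y(t)=\re\big(a_Te^{i\omega(t+T)}\big)+O(\varpi_T(t))\quad\text{on }[-T,0],
\end{equation}
with $a_T$ bounded. We may assume that $a_T\to a_*$.

\emph{The inner region.} We have $|\Psi_k|/\Lambda\leq\max\{r^{-\beta},e^{-\beta T}\}$. By (F2), a subsequence of $\Psi_k/\Lambda$ converges in $C^\infty_{loc}(\r^n)$ to a bounded radial function $\Psi$. The difference $\Psi-\ell Z_k$ solves the homogeneous linearized equation at $W$ and vanishes at the origin. By Proposition \ref{prop:unique}, $\Psi=\ell Z_k$. Comparing \eqref{middle} with Proposition \ref{prop:inner},
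$$a_*=\ell\,\nu^{k-1}a_W .$$

\emph{The outer region.} Multiply \eqref{eqpsi} by $e^{\mu T}/\Lambda$. The argument of $\G$ is then bounded by $Cr^{-\beta-2\gamma}$, with $\beta+2\gamma<n$, and the term coming from $g_k$ tends to zero pointwise. By (F1) and \eqref{middle}, a subsequence of $\tilde y$ converges locally uniformly on $\r$ to some $y_*\in\mathcal Y$, with $a(y_*)=a_*\zeta$.

\emph{Conclusion.} Suppose that $\ell=0$. Then $\Psi=0$ and $a_*=0$, and so $y_*=0$ by Lemma \ref{lem:outer}. For each $L$, it follows that $\tilde y\to0$ uniformly on $(-\infty,-T+L]$ and on $[-L,0]$. In between, $|\tilde y|\leq o(1)+Ce^{-\delta L}$. This contradicts $\sup_{t\leq0}|\tilde y|=1$.

Hence $\ell>0$ for every sequence. So $\Lambda$ is bounded and $\Psi_k\to Z_k$. Along our subsequence $y_k\to y_*/\ell$, an element of $\mathcal Y$ with amplitude $\nu^{k-1}a_W\zeta$. Every $\zeta$ on the unit circle occurs for some sequence, and $a_W\neq0$, so $a$ is onto. By Lemma \ref{lem:outer},
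$$e^{\mu T}c^{(k)}(T)=y_k(0)\to\re(\kappa_0\nu^{k-1}a_W\zeta).$$
Since the sequence was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Integrating the expansion of $c'$ from $T$ to $\infty$,
$$c(T)-c(\infty)=\re(\kappa_0a_W\nu^{-1}e^{\nu T})+o(e^{-\mu T}).$$
The parameter $\lambda$ is a smooth function of $c$ with positive derivative. With Proposition \ref{prop:match}, this gives \eqref{spiral} with $a_0\neq0$.

By \eqref{spiral} with $k=1,2$, the large zeros of $\lambda'$ are simple and form a sequence $T_j=\pi j/\omega+\mathrm{const}+o(1)$. By \eqref{spiral} with $k=0$,
$$\lambda(T_j)-\lambda_\infty=(-1)^j\big(C_0+o(1)\big)e^{-\pi\mu j/\omega},\qquad C_0\neq0 .$$
On each interval $[T_j,T_{j+1}]$ the function $\lambda$ is strictly monotone. It takes the value $\lambda_\infty$ exactly once there, so $\mathcal N(\lambda_\infty)=\infty$. A value at small distance $\varepsilon>0$ from $\lambda_\infty$ is taken on $\frac{\omega}{\pi\mu}\log\frac1\varepsilon+O(1)$ of these intervals.

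On the remaining half-line, $\lambda'$ has finitely many zeros, by analyticity and Lemma \ref{lem:nofold}. So this part of the curve contributes a bounded number of solutions for each $\lambda$. This proves \eqref{count}. Finally, a value $\lambda\neq\lambda_\infty$ is not taken for large $T$, and therefore $\mathcal N(\lambda)<\infty$.
\end{proof}

\end{document}
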